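\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage{hyperref}

\newtheorem{ingredient}{Ingredient}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lip}{\operatorname{Lip}}
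\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dimH}{\dim_{\textup{H}}}
\newcommand{\dimP}{\dim_{\textup{P}}}

\begin{document}

\title[Distance sets of Ahlfors regular sets]{Lebesgue measure of distance sets of Ahlfors regular sets in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the threshold in the distance set problem for Ahlfors regular sets in $\R^3$. It equals $1$, whereas the threshold for general sets is $3/2$. More precisely, if $E\subset\R^d$ is Ahlfors regular of dimension $>\lfloor d/2\rfloor$, then
$$\De_x(E):=\{|x-y|:y\in E\}$$
has positive Lebesgue measure for almost every $x\in E$. In particular, the pinned Falconer conjecture holds for Ahlfors regular sets in every dimension. This follows from a sharp theorem for two sets, in which regularity is required only of the pins. The proof combines a martingale over spherical slices with a Dolgopyat-type cancellation.
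\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$. Given $E\subset\R^d$ and $x\in\R^d$, write
\[ \De(E):=\{|y-y'|:y,y'\in E\},\qquad \De_x(E):=\{|x-y|:y\in E\}. \]
For $t>0$, a compact set $F$ with more than one point is \textbf{Ahlfors $t$-regular} if $\cH^t(F\cap B(x,r))\sim r^t$ for all $x\in F$ and $0<r\le\diam F$.

We call a nonempty closed set $F$ \textbf{$j$-nonflat} if there are $c,r_0>0$ with the following property: for every $x\in F$, every $0<r\le r_0$ and every $(j-1)$-plane $P$ through $x$, some point of $F\cap B(x,r)$ is at distance at least $cr$ from $P$. This is essentially the diffuseness condition of \cite{BFKRW}. Every Ahlfors $t$-regular set with $t>j-1$ is $j$-nonflat, because the $cr$-neighborhood of $P$ carries only a fraction $O(c^{t-j+1})$ of the measure of $F\cap B(x,r)$.

Our main theorem is the following.

\begin{theorem}\label{main}
Let $j$ be an integer with $1\le j\le\frac{d+1}2$, and let $F\subset\R^d$ be $j$-nonflat. If $E\subset\R^d$ is a Borel set with
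\begin{equation}\label{cond}
\dimH(E)>d-j,
\end{equation}
then $|\De_x(E)|>0$ for some $x\in F$. If $F$ is Ahlfors $t$-regular with $t>j-1$, then this holds for $\cH^t$-almost every $x\in F$.
\end{theorem}

\begin{remark}
Condition \eqref{cond} is sharp for every such $d$ and $j$, including the strict inequality. Let $Z\subset[1,2]$ be a compact null set of Hausdorff dimension $1$, and take
\[ F=[0,1]^j\times\{0\},\qquad E=\{0\}\times\{z\in\R^{d-j}:|z|\in Z\}. \]
Then $\dimH(E)=d-j$, and $\De_x(E)=\{(|x|^2+r^2)^{1/2}:r\in Z\}$ is null for every $x\in F$.
\end{remark}

Taking $F=E$ proves the pinned Falconer conjecture for Ahlfors regular sets. When $d$ is odd, the resulting exponent is smaller than $\frac d2$.

\begin{corollary}\label{corAD}
If $E\subset\R^d$ is Ahlfors $s$-regular and
\[ s>\Big\lfloor\frac d2\Big\rfloor, \]
then $|\De_x(E)|>0$ for $\cH^s$-almost every $x\in E$.
\end{corollary}
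\begin{proof}
Put $j=\lceil d/2\rceil$. Then $s>d-j\ge j-1$, and Theorem \ref{main} applies with $F=E$.
\end{proof}

In three dimensions this gives the exact threshold.

\begin{corollary}\label{cor3}
If $E\subset\R^3$ is Ahlfors $s$-regular with $s>1$, then $|\De_x(E)|>0$ for $\cH^s$-almost every $x\in E$. The exponent $1$ cannot be lowered, even for the weaker conclusion $|\De(E)|>0$.
\end{corollary}
\begin{proof}
The first assertion is Corollary \ref{corAD}. For the second, let $n\ge2$, and let $E$ be the set of numbers in $[0,1]$ whose digits in base $3n$ lie in $\{0,\dots,n\}$, placed on a line in $\R^3$. It is Ahlfors regular of dimension $\frac{\log(n+1)}{\log 3n}$, which tends to $1$. The elements of $E-E$ have digits in $\{-n,\dots,n\}$, and $2n+1<3n$. Hence $|\De(E)|=0$.
\end{proof}

\begin{remark}
In Corollary \ref{cor3}, Ahlfors regularity cannot be replaced by equality of the Hausdorff and packing dimensions. For that larger class, no exponent below $\frac d2$ suffices; see Section \ref{secexample}. For $d\ge4$, we do not know whether the exponent in Corollary \ref{corAD} is optimal.
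\end{remark}

\subsection{Historical results}

Falconer \cite{Falconer} showed that $\dimH(E)>\frac{d+1}2$ implies $|\De(E)|>0$, and gave lattice examples showing that no exponent below $\frac d2$ can suffice. The conjecture that $\frac d2$ does suffice was recently proved by OpenAI \cite{OpenAI}; see also \cite{BIY,ILLLR}. That theorem concerns unpinned distances. For pinned distances, Guth, Iosevich, Ou and Wang \cite{GIOW} obtained the exponent $\frac54$ in the plane. Du, Ou, Ren and Zhang \cite{DORZ} obtained $\frac d2+\frac14-\frac1{8d+4}$ for $d\ge3$, which is $\frac{12}7$ in $\R^3$.

The problem for Ahlfors regular sets was taken up by Orponen \cite{Orponen}, who proved that $\dimP\De(E)=1$ for planar Ahlfors regular sets of dimension at least $1$. For planar sets with $\dimH(E)=\dimP(E)>1$, Shmerkin \cite{Shmerkin} found pinned distance sets of Hausdorff dimension $1$, and Liu \cite{Liu} found pinned distance sets of positive measure. Thus the case $d=2$ of Corollary \ref{corAD} is due to Liu. In $\R^d$, Shmerkin and Wang \cite{SW} obtained pinned distance sets of Hausdorff dimension $1$ for sets whose Hausdorff and packing dimensions both equal $\frac d2$.

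The closest results to Theorem \ref{main} are those of Orponen and Shmerkin \cite{OS} and of Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}. They discovered that non-concentration of the parameters at all scales rules out the lattice examples in projection theory. In particular, it is proved in \cite{CSWZ} that $\dimH\De_x(E)=\min\{\dimH(E),1\}$ for almost every $x$ with respect to a \emph{spread-out} measure. Such a measure has to avoid \emph{hyperplanes} at most locations and scales, and Ahlfors $s$-regularity guarantees this only when $s>d-1$. Theorem \ref{main} allows the pins to be flat in $d-j$ directions, which may change with the location and the scale, and its conclusion is positive measure.

\subsection{Structure of the paper}
Section \ref{secoverview} describes the argument informally. Section \ref{secreduction} organizes the pins into a tree and reduces Theorem \ref{main} to Proposition \ref{reduced}. Section \ref{secgoodbad} defines the good part of the measure. Section \ref{seccells} proves the cancellation lemma, and Section \ref{secslices} proves a structure lemma for spherical slices. These are combined in Section \ref{secgood}, and the proof is completed in Section \ref{secproof}. Section \ref{secexample} contains the example mentioned above.

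\subsection{Notation}
We write $X\lesssim Y$ if $X\le CY$, and $X\sim Y$ if $X\lesssim Y\lesssim X$. From Section \ref{secgoodbad} on, $C$ may depend on the fixed measure and tree of Proposition \ref{reduced}, but never on the frequency. Planes are affine, and $\pi_W$ is the orthogonal projection onto $W$. We put $d^x(y)=|x-y|$ and denote push-forward by $d^x_*$. The variance of a vector-valued random variable $X$ is $\bE|X-\bE X|^2$. The Fourier transform is $\wh\phi(\xi)=\int\phi(t)e^{-it\xi}dt$.

\section{An overview of the proof}\label{secoverview}

This section is informal, and nothing in it is used in the proofs.

\subsection{Cancellation on a spherical slice}
Let $\nu$ be an $s$-dimensional Frostman measure on $E$, and let $M$ be a large integer. We choose a pin $x\in F$ at random, one scale $M^{-u}$ at a time. We want the part of $d^x_*\nu$ at frequency $R\sim M^a$ to be small in $L^1$. This amounts to cancellation in the average of $e^{iR|x-z|}$ over a typical \emph{slice}, that is, over the restriction of $\nu$ to a shell around $x$ whose thickness is a little larger than $R^{-1}$.

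The averages over the intersections of the slice with $M^{-b}$-cubes form a martingale in $b$. Its mean square can only decrease as we pass from small cubes to large ones. We look for many levels $b$ at which it decreases by a definite factor.

Move $x$ by $M^{-u}v$, where $u\approx a-b$. On an $M^{-b}$-cube seen from $x$ in the direction $\theta$, the phase changes by a constant plus a multiple of $M^b\langle\pi_{\theta^\perp}v,z\rangle$. If this function is not nearly constant on the slice, then the averages over the subcubes cannot be aligned for both positions of the pin.

\begin{ingredient}[Lemma \ref{dichotomy}]
If the difference of two phases has noticeable variance on a cube, then at least one of the phases exhibits cancellation on that cube.
\end{ingredient}

This is Dolgopyat's mechanism \cite{Dolgopyat}. It was adapted to a pair of trees by Dyatlov and Jin \cite{DJ} in their proof of a fractal uncertainty principle, and extended to higher dimensions by Backus, Leng and Tao \cite{BLT}. As they do, we use a norm that also records a derivative. In our setting one of the two measures is a slice, which has no regularity and changes whenever the pin moves. We therefore run the martingale for a fixed pin first, and only afterwards use the randomness of the pin to count the cancellations.

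\subsection{Counting dimensions}
The pin can be moved along a $j$-plane at every scale. If $\theta$ is not parallel to this plane, the vectors $\pi_{\theta^\perp}v$ span a $j$-dimensional subspace of $\theta^\perp$. Its orthogonal complement in $\theta^\perp$ has dimension $d-j-1$. A typical slice has dimension at least $s-1$, which is larger by \eqref{cond}.

\begin{ingredient}[Lemma \ref{widelem}]
At a positive proportion of the levels, a typical slice is not concentrated near any $(d-j-1)$-plane.
\end{ingredient}

\begin{ingredient}[Lemma \ref{goodlem}]
For almost every pair $(x,y)$ and most $u\le a$, the point $y$ is at distance at least $a^{-\kappa}$ from the $j$-plane along which the pin moves at scale $M^{-u}$.
\end{ingredient}

Here $\kappa>0$ is small. We discard the pairs for which the last statement fails. Removing a part of $\nu$ that depends on the frequency and on the pin is a form of the good-bad decomposition of \cite{GIOW}; pin-dependent multiscale versions appear in \cite{Liu,GLW}. Each cancellation gains only a factor $1-a^{-O(\kappa)}$, but there are $a^{1-O(\kappa)}$ of them. The resulting bound $e^{-\sqrt a}$ is summable in $a$.

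\section{Trees of pins and a reduction}\label{secreduction}

\begin{definition}\label{deftree}
Let $0<c_0\le1$, and let $M\ge20d/c_0$ be an integer. A \textbf{$(j,c_0,M)$-tree} in $\R^d$ is a rooted tree in which each vertex $\om$ carries a point $x_\om\in\R^d$ and has finitely many children $\om0,\om1,\dots,\om j,\dots$. Write $|\om|$ for the depth of $\om$ and $v_i(\om)=M^{|\om|}(x_{\om i}-x_\om)$. We require:
\begin{enumerate}[label=(\roman*)]
\item $v_0(\om)=0$, and $|v_i(\om)|\le2$ for every child $\om i$;
\item $|\sum_{i=1}^j\al_iv_i(\om)|\ge c_0|\al|$ for all $\al\in\R^j$;
\item each vertex has a probability distribution on its children, and all these probabilities are bounded below by one number $p_0>0$.
\end{enumerate}
We write $\Pi_\om$ for the $j$-plane $x_\om+\operatorname{span}\{v_1(\om),\dots,v_j(\om)\}$.
\end{definition}

The probabilities in (iii) define a random infinite path starting at the root $\emptyset$. We also denote paths by $\om$, and we write $\om|u$ for the vertex at depth $u$. The \textbf{pin} of the path is $x(\om)=\lim_u x_{\om|u}$. It satisfies
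\begin{equation}\label{pinclose}
|x(\om)-x_{\om|u}|\le3M^{-u}.
\end{equation}

\begin{proposition}\label{reduced}
Let $d\ge2$, $1\le j\le\frac{d+1}2$ and $s>d-j$. Let $\nu$ be a probability measure on $[0,1)^d$ such that $\nu(B(y,r))\lesssim r^s$ for all balls and $\nu(\Pi)=0$ for all $j$-planes $\Pi$. Fix a $(j,c_0,M)$-tree with $\dist(x_\emptyset,[0,1)^d)\ge10$. Then $d^{x(\om)}_*\nu$ is absolutely continuous for almost every path $\om$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} assuming Proposition \ref{reduced}]
\textbf{Step 1. Construction of the trees.}
Let $x\in F$ and $r\le r_0$. Applying nonflatness $j$ times gives points $x+rv_1,\dots,x+rv_j\in F$ with $|v_i|\le1$ and
\[ \dist(v_i,\operatorname{span}\{v_1,\dots,v_{i-1}\})\ge c. \]
The smallest singular value of $(v_1,\dots,v_j)$ is then bounded below in terms of $c$ and $j$. Dilate $\R^d$ by $M^k$, with $k$ so large that $r_0$ becomes at least $1$. Repeating this choice with $r=1,M^{-1},M^{-2},\dots$, and using equal probabilities, we obtain a $(j,c_0,M)$-tree rooted at any prescribed point of $F$. All its pins lie in $F$. The constant $c_0$ does not depend on $M$ or $k$.

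If $F$ is Ahlfors $t$-regular, we use instead the nested cubes of \cite[Theorem 2.1]{KRS}. For $M\ge10$, that theorem gives nested Borel partitions $\mathcal Q_u$, $u\in\Z$, of $F$ with the following properties. Each $Q\in\mathcal Q_u$ has a center $x_Q\in F$ such that
\[ F\cap B(x_Q,\tfrac13M^{-u})\subset Q\subset B(x_Q,2M^{-u}), \]
and each center of level $u$ is also a center of level $u+1$. After the same dilation, take any $Q_0\in\mathcal Q_0$ as the root, its descendants as the vertices, and the ratios of $\cH^t$-measures as the probabilities. Condition (iii) follows from regularity. Child $0$ of $Q\in\mathcal Q_u$ is the child with center $x_Q$. Children $1,\dots,j$ are those containing the points found above for $x=x_Q$ and $r=M^{-u}/4$. Replacing these points by the centers changes each $v_i(\om)$ by at most $2/M$. So for large $M$, condition (ii) holds with $c_0$ independent of $M$ and $k$. The law of the pin is the normalized restriction of $\cH^t$ to $Q_0$.

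In both constructions, fix a large $M\ge20d^2/c_0$. It remains to show that if $k$ is large, then almost every pin $x$ of each of these trees satisfies $|\De_x(E)|>0$.

\medskip
\textbf{Step 2. Choice of the measure.}
Before dilating, use Frostman's lemma to choose $s>d-j$ and a nonzero measure $\nu$, supported on a compact subset of $E$, with $\nu(B(y,r))\lesssim r^s$.

Suppose first that $\nu$ vanishes on all $j$-planes. If $k$ is large, then after the dilation, wherever $x_\emptyset$ lies, there is a unit lattice cube of positive measure at distance at least $10$ from $x_\emptyset$. Restrict $\nu$ to this cube, normalize, translate, and apply Proposition \ref{reduced}.

Suppose next that $\nu(\Pi)>0$ for some $j$-plane $\Pi$. Then $j\ge s>d-j$, which forces $d=2j-1$ and $j\ge2$. For each vertex $\om$, the planes $\Pi_\om$ and $\Pi$ have a common direction. So there is a unit vector $\al$ for which $\sum\al_iv_i(\om)$ is parallel to $\Pi$. By (ii), some $1\le i\le j$ satisfies
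\[ |\pi_\Pi x_{\om i}-\pi_\Pi x_\om|\ge (c_0/j)M^{-|\om|}. \]
After relabeling this child as child $1$, the points $\pi_\Pi x_\om$ form a $(1,c_0/j,M)$-tree in $\Pi\cong\R^j$. Since $s>j-1\ge1$, the measure $\nu|_\Pi$ vanishes on lines. Choose a unit cube in $\Pi$ as before, and apply Proposition \ref{reduced} with $(j,1)$ in place of $(d,j)$. This gives $|\De_{\pi_\Pi x}(E\cap\Pi)|>0$ for almost every pin $x$. For $y\in\Pi$ we have $|x-y|^2=|\pi_\Pi x-y|^2+\dist(x,\Pi)^2$, and hence $|\De_x(E)|>0$.
\end{proof}

In Sections \ref{secgoodbad}--\ref{secproof}, we fix $\nu$ and the tree from Proposition \ref{reduced}. Let $\mu$ be the law of $x(\om)$. Let $\cD_b$ be the collection of half-open $M$-adic cubes $Q\subset[0,1)^d$ of side $M^{-b}$ with $\nu(Q)>0$. We write $z_Q$ for the center of $Q$, and $Q_b(y)$ for the cube of $\cD_b$ containing $y$.

\section{The good-bad decomposition}\label{secgoodbad}

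Fix an open ball $B_0$ containing $[0,1]^d$ and $B(x_\emptyset,4)$. For a plane $P$, put
\[ P(\e):=\{z\in B_0:\dist(z,P)<\e\}. \]

\begin{lemma}\label{decay}
There is $\tau>0$ such that $(\mu+\nu)(P(\e))\lesssim\e^\tau$ for all $(j-1)$-planes $P$. Moreover, for $j$-planes $\Pi,\Pi'$,
\begin{equation}\label{twoplanes}
\Pi'(\e)\not\subset\Pi(\e^{1/2})\quad\Longrightarrow\quad(\mu+\nu)\big(\Pi(\e)\cap\Pi'(\e)\big)\lesssim\e^{\tau/2}.
\end{equation}
\end{lemma}
\begin{proof}
We have $\nu(P(\e))\lesssim\e^{s-j+1}$, and $s>d-j\ge j-1$. To treat $\mu$, fix a vertex $\om$ of depth $u$. There is a unit vector $\al$ with $\sum\al_iv_i(\om)$ perpendicular to $P$. By (ii), one of $x_{\om0},\dots,x_{\om j}$ is at distance at least $c_0M^{-u}/(2j)\ge10M^{-u-1}$ from $P$. By \eqref{pinclose}, the pins of all paths through this child avoid $P(M^{-u-1})$. Using this for $u=0,\dots,n-1$, we get $\mu(P(M^{-n}))\le(1-p_0)^n$. This proves the first assertion.

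For \eqref{twoplanes}, we may assume that $\e$ is small and that the intersection is nonempty. There is a $1$-Lipschitz affine function $\ell$ which vanishes on $\Pi$ and is at least $\e^{1/2}$ at some point of $\Pi'(\e)$. On the intersection we have $|\ell|<\e$. Hence the gradient of $\ell|_{\Pi'}$ has size $\gtrsim\e^{1/2}$. It follows that the intersection lies within $O(\e^{1/2})$ of the $(j-1)$-plane $\Pi'\cap\{\ell=0\}$.
\end{proof}

We have no rate of decay for $\nu$ near $j$-planes. The next lemma recovers one for typical pairs of points. Counting heavy planes through their small pairwise intersections is familiar from radial projection theory, for instance \cite{OSW}. The observation that the mass first excluded at each scale is summable also appears in \cite{OpenAI,BIY}.

Put $\e_n=2^{-4^n}$, so that $\e_{n-1}=\e_n^{1/4}$, and put $\beta=\tau/10$. A $j$-plane $\Pi$ is \textbf{$n$-heavy} if $\nu(\Pi(\e_n))>\e_n^\beta$. Define
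\[ Y_n(x):=\bigcup\{\Pi(\e_n):\Pi\text{ is $n$-heavy and }x\in\Pi(\e_n)\}. \]

\begin{lemma}\label{heavy}
For $\mu\times\nu$-almost every $(x,y)$, we have $y\notin Y_n(x)$ for all large $n$.
\end{lemma}
\begin{proof}
Let $n$ be large. Choose $n$-heavy planes $\Pi_1,\Pi_2,\dots$ for as long as possible, subject to $\Pi_k(\e_n)\not\subset\Pi_i(\e_n^{1/2})$ for $i<k$. If $k$ planes have been chosen, then \eqref{twoplanes} and inclusion-exclusion give
\[ 1\ge k\e_n^\beta-O(k^2\e_n^{\tau/2}). \]
This fails for $k=\lceil2\e_n^{-\beta}\rceil$. So the process stops after $O(\e_n^{-\beta})$ steps, and then every $n$-heavy plane $\Pi$ satisfies $\Pi(\e_n)\subset\Pi_k(\e_n^{1/2})$ for some $k$.

Let $X_n$ be the union of the sets $\Pi_i(\e_n^{1/2})\cap\Pi_k(\e_n^{1/2})$ over all pairs $(i,k)$ with $\Pi_k(\e_n^{1/2})\not\subset\Pi_i(\e_{n-1})$. By \eqref{twoplanes}, $\mu(X_n)\lesssim\e_n^{\tau/4-2\beta}$, which is summable. Hence $\mu$-almost every $x$ lies in only finitely many $X_n$.

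Fix such an $x$ and a large $n$ with $Y_n(x)\ne\emptyset$. Choose $i$ with $x\in\Pi_i(\e_n^{1/2})$. Since $x\notin X_n$, every set $\Pi_k(\e_n^{1/2})$ that contains $x$ lies in $\Pi_i(\e_{n-1})$. Therefore
\[ x\in Y_n(x)\subset\Pi_i(\e_{n-1}). \]
If $\Pi_i$ is $(n-1)$-heavy, then $Y_n(x)\subset Y_{n-1}(x)$. Otherwise $\nu(Y_n(x))\le\e_{n-1}^\beta$. In either case $\nu(Y_n(x)\setminus Y_{n-1}(x))\le\e_{n-1}^\beta$. Consequently, for all large $n$,
\[ \nu\Big(\bigcup_{m\ge n}Y_m(x)\Big)\le\sup_\Pi\nu(\Pi(\e_{n-1}))+\sum_{m\ge n}\e_m^\beta. \]
The supremum tends to $0$ by compactness, because $\nu$ vanishes on $j$-planes. This proves the lemma.
\end{proof}

Let $\eta,\kappa\in(0,\frac1{10})$. We fix $\eta$ in Section \ref{secslices} and $\kappa$ in Section \ref{secgood}.

\begin{definition}\label{defgood}
Let $a\ge1$ be an integer. A point $y$ is \textbf{$a$-good} for the path $\om$ if
\[ \#\{0\le u\le a:\dist(y,\Pi_{\om|u})<2a^{-\kappa}\}\le\eta a. \]
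We write $\mathcal G_a(\om)$ for the collection of cubes in $\cD_{\lceil\eta a\rceil}$ that contain an $a$-good point.
\end{definition}

\begin{lemma}\label{goodlem}
For almost every $\om$, $\nu$-almost every $y$ is $a$-good for all large $a$.
\end{lemma}
\begin{proof}
For large $m$, put $\rho_m=2\cdot2^{-\kappa m}$, and choose $n=n(m)$ with $\e_{n+1}<\rho_m\le\e_n$. By considering $2^m\le a<2^{m+1}$, it suffices to show that almost surely
\[ \#\{m\le u\le2^{m+1}:y\in\Pi_{\om|u}(\e_n)\}=o(2^m). \]
For these $u$ we have $x(\om)\in\Pi_{\om|u}(\e_n)$, by \eqref{pinclose}. So Lemma \ref{heavy} shows that, almost surely, the $n$-heavy planes contribute nothing once $m$ is large. The expected contribution of the other planes is $\lesssim2^m\e_n^\beta\le2^m\rho_m^{\beta/4}$. Since $\sum_m\rho_m^{\beta/4}<\infty$, this contribution is almost surely $o(2^m)$.
\end{proof}

\section{Cells and a cancellation lemma}\label{seccells}

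In this section $\ga>0$ is small, and implicit constants do not depend on $\ga$. Put $A=\ga^{-2}$, and let $L$ be the least integer with $M^L\ge A$. Fix a nonzero Schwartz function $\phi$ on $\R$ such that $\wh\phi\ge0$ and $\wh\phi$ is supported in $[-1,1]$. Define
\[ w(t)=(1+|t|/A)^{-4},\qquad\psi(t)=e^{it}\phi(t/A),\qquad\psi_r=\psi(\cdot-r). \]
Let $H$ be the Hilbert space $L^2(\R,A^{-1}w(t)^2dt)$, with norm $\|\cdot\|$. From
\begin{equation}\label{slow}
w(t+t')\le w(t)(1+|t'|/A)^4
\end{equation}
we obtain $\|\psi_r\|\lesssim w(r)$.

Choose a Schwartz function $\chi$ with $\chi*\phi=\phi'$, and let $\mathcal B$ be convolution with $A^{-1}e^{it}\chi(t/A)$. By \eqref{slow}, the operator $\mathcal B$ has norm $O(1)$ on $H$. Also $\frac d{dr}\psi_r=-(i+A^{-1}\mathcal B)\psi_r$. Hence
\begin{equation}\label{translate}
\psi_{r+\si}=T_\si\psi_r,\qquad\text{where } T_\si:=e^{-i\si}\exp(-\si A^{-1}\mathcal B).
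\end{equation}

For a Lipschitz function $U$ on a cube $Q$, whose values are scalars or bounded operators on $H$, put
\[ \|U\|_Q:=\max\Big\{\sup_Q\|U\|,\ \diam(Q)\Lip(U)\Big\}. \]
Note that $\|UU'\|_Q\le2\|U\|_Q\|U'\|_Q$.

\begin{definition}
A \textbf{cell} of level $b$ is a pair $(Q,\zeta)$, where $Q\in\cD_b$ and $\zeta$ is a bounded continuous real function on $Q$. Its mass and its probability measure are
\[ f(Q,\zeta)=\int_Qw(\zeta)\,d\nu,\qquad d\nu_{Q,\zeta}=\frac{1_Q\,w(\zeta)\,d\nu}{f(Q,\zeta)}. \]
We also define
\begin{align*}
h(Q,\zeta)&=\frac1{f(Q,\zeta)}\int_Q\psi_{\zeta(z)}\,d\nu(z)\in H,\\
h^\sharp(Q,\zeta)&=\frac1{f(Q,\zeta)}\sup_{\|U\|_Q\le1}\Big\|\int_QU(z)\psi_{\zeta(z)}\,d\nu(z)\Big\|,
\end{align*}
where $U$ is operator-valued. The \textbf{amplitude} of the cell is
\[ S(Q,\zeta)=\max\{\|h(Q,\zeta)\|,\ \ga h^\sharp(Q,\zeta)\}. \]
\end{definition}

Since $\|\psi_r\|\lesssim w(r)$, we always have $S\lesssim1$. The term $h^\sharp$ is included so that all errors below are small relative to the amplitude, even when the amplitude itself is very small.

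Let $l\ge1$, and let $\{Q_k\}$ be the cubes of $\cD_{b+l}$ inside $Q$. We attach the subscript $k$ to the quantities of the cell $(Q_k,\zeta)$, and put $q_k=f_k/f$. Then $\sum q_k=1$ and $h=\sum q_kh_k$. If $\|U\|_Q\le1$, then $\|U-U(z_{Q_k})\|_{Q_k}\le M^{-l}$. Therefore
\begin{equation}\label{sharp}
\ga h^\sharp\le\ga\sum_kq_k\big(\|h_k\|+M^{-l}h_k^\sharp\big)\le\frac12\sum_kq_kS_k.
\end{equation}
Together with $h=\sum q_kh_k$, this gives
\begin{equation}\label{submart}
S^2\le\sum_kq_kS_k^2.
\end{equation}

\begin{definition}
The cell $(Q,\zeta)$ is \textbf{contracting} if, with $l=L$,
\[ S^2\le(1-\ga)\sum_kq_kS_k^2. \]
\end{definition}

\begin{lemma}\label{iterate}
Let $(Q,\zeta)$ be a cell of level $b_0$, and let $b_1\ge b_0$. Let $N(z,\zeta)$ be the number of $b\in[b_0,b_1]$ for which $(Q_b(z),\zeta)$ is contracting. Then
\[ S(Q,\zeta)^2\lesssim\int(1-\ga)^{N(z,\zeta)/L}\,d\nu_{Q,\zeta}(z). \]
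\end{lemma}
\begin{proof}
Let $C$ be an upper bound for $S^2$ over all cells, and let $N_b(z)$ count the contracting levels in $[b,b_1]$. We prove by downward induction on $b$ that
\[ S(Q',\zeta)^2\le C\int(1-\ga)^{N_b/L}\,d\nu_{Q',\zeta}\qquad(Q'\in\cD_b,\ Q'\subset Q). \]
This is clear for $b>b_1$. If $(Q',\zeta)$ is not contracting, then $N_b=N_{b+1}$ on $Q'$, and we use \eqref{submart} with $l=1$. If it is contracting, we use the bound at level $b+L$ together with $N_b\le N_{b+L}+L$.
\end{proof}

\begin{lemma}[Cancellation lemma]\label{dichotomy}
There is a constant $C_1$ with the following property. Let $(Q,\zeta)$ be a cell, and let $\si:Q\to\R$ satisfy
\[ \|\si\|_Q\le1,\qquad\Var_{\nu_{Q,\zeta}}(\si)\ge C_1\ga. \]
Then at least one of the cells $(Q,\zeta)$ and $(Q,\zeta+\si)$ is contracting.
\end{lemma}
\begin{proof}
Take $l=L$, and mark the quantities belonging to $\zeta+\si$ with a tilde. Put $\si_k=\si(z_{Q_k})$ and $\Lambda^2=\sum q_kS_k^2$.

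We first compare the two cells. By \eqref{translate},
\[ \|T_{\si(\cdot)}-e^{-i\si_k}\|_{Q_k}\lesssim M^{-L}+A^{-1}\lesssim\ga^2. \]
By \eqref{slow}, $\wt f_k=(1+O(\ga^2))f_k$, and hence $\wt q_k=(1+O(\ga^2))q_k$. The definition of $h_k^\sharp$ now gives
\[ \|\wt h_k-e^{-i\si_k}h_k\|\lesssim\ga^2h_k^\sharp\le\ga S_k,\qquad\wt h_k^\sharp\le(1+O(\ga^2))h_k^\sharp. \]
Thus $\wt S_k\le(1+O(\ga))S_k$. Exchanging the roles of $\zeta$ and $\zeta+\si$ gives the reverse bound. It follows that
\begin{equation}\label{compare}
\wt\Lambda=(1+O(\ga))\Lambda,\qquad\|\wt h-h^*\|\lesssim\ga\Lambda,\qquad\text{where }h^*:=\sum_kq_ke^{-i\si_k}h_k.
\end{equation}

Suppose that neither cell is contracting. Then $\Lambda>0$ by \eqref{submart}. By \eqref{sharp} we have $\ga h^\sharp\le\Lambda/2$, so $\|h\|^2>(1-\ga)\Lambda^2$. In the same way $\|\wt h\|^2>(1-\ga)\wt\Lambda^2$, and then \eqref{compare} gives $\|h^*\|^2\ge(1-O(\ga))\Lambda^2$. Since $H$ is a Hilbert space,
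\begin{align*}
\sum_kq_k\|h_k-h\|^2&\le\Lambda^2-\|h\|^2\lesssim\ga\Lambda^2,\\
\sum_kq_k\|e^{-i\si_k}h_k-h^*\|^2&\le\Lambda^2-\|h^*\|^2\lesssim\ga\Lambda^2.
\end{align*}
Combining these, we get $\sum_kq_k\|e^{-i\si_k}h-h^*\|^2\lesssim\ga\|h\|^2$. Therefore
\[ \sum_{k,k'}q_kq_{k'}|e^{-i\si_k}-e^{-i\si_{k'}}|^2\lesssim\ga. \]
We have $|\si_k-\si_{k'}|\le2$, and $|\si-\si_k|\le\ga^2$ on $Q_k$. Hence $\Var_{\nu_{Q,\zeta}}(\si)\lesssim\ga$, which is a contradiction if $C_1$ is large.
\end{proof}

\section{A structure lemma for spherical slices}\label{secslices}

From now on $a$ is a large integer, and
\begin{equation}\label{parameters}
M^{a-2}\le R\le M^{a+2},\qquad\ga=a^{-3\kappa},\qquad A=a^{6\kappa}.
\end{equation}
For a pin $x$ and $r\in\R$, put $\zeta_{x,r}(z)=R|x-z|-r$. The measure $\nu_{Q,\zeta_{x,r}}$ is a weighted slice of $\nu|_Q$ along the sphere of radius $r/R$ around $x$.

To pick a typical slice, let $y$ have law $\nu$, and let $t$ be an independent real random variable with density $w/\|w\|_1$. Note that $\|w\|_1\sim A$. Define
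\[ \zeta_{x,y,t}(z)=R(|x-z|-|x-y|)+t. \]
The substitution $r=R|x-y|-t$ shows that, for every nonnegative measurable $\Psi$,
\begin{equation}\label{tag}
\bE_{y,t}\Psi(y,\zeta_{x,y,t})=\frac1{\|w\|_1}\int_\R\int\Psi(z,\zeta_{x,r})\,w(\zeta_{x,r}(z))\,d\nu(z)\,dr.
\end{equation}

\begin{definition}
Let $\lambda>0$. A cell $(Q,\zeta)$ of level $b$ is \textbf{wide} for the pin $x$ if
\[ \Var_{\nu_{Q,\zeta}}(\pi_Wz)\ge\lambda M^{-2b} \]
for every $j$-dimensional subspace $W$ perpendicular to $z_Q-x$.
\end{definition}

\begin{lemma}[Structure lemma]\label{widelem}
There are $\lambda,\eta,c>0$, depending only on $d,j,s,M$, such that the following holds for all large $a$ and every pin $x$. Outside a set of $(y,t)$ of probability $O(M^{-ca})$, the cell $(Q_b(y),\zeta_{x,y,t})$ is wide for $x$ for at least $6\eta a$ levels $b\in[0,a]$.
\end{lemma}
\begin{proof}
Put $m=d-j-1\ge0$ and $\de=s-m-1>0$. Let $K$ be a large integer, and put $\lambda=M^{-K(d+2)}$. For a cell $(Q,\zeta)$ of level $b$, define
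\[ \Theta(Q,\zeta):=\sum_{Q'\in\cD_{b+K}}\nu_{Q,\zeta}(Q')^{1/2}. \]
By Cauchy--Schwarz, $1\le\Theta\le M^{Kd/2}$. Call the cell \textbf{thin} if
\[ \nu_{Q,\zeta}\{|\zeta|>M^{\eta a/2}\}\le M^{-Kd}. \]

\textbf{Step 1.} Let $\eta a\le b\le(1-\eta)a$, and let $(Q,\zeta_{x,r})$ be a cell of level $b$ that is thin and not wide for $x$. We claim that
\begin{equation}\label{narrow}
\Theta(Q,\zeta_{x,r})\le C_2M^{Km/2},
\end{equation}
where $C_2\ge1$ depends only on $d$.

Let $\theta$ be the unit vector in the direction $z_Q-x$, and let $W\perp\theta$ be a subspace for which wideness fails. By Chebyshev's inequality, $\pi_Wz$ is within $M^{-b-K}$ of its mean outside a set of $\nu_{Q,\zeta_{x,r}}$-measure $M^{-Kd}$. On $Q$ we have
\[ |x-z|=|x-z_Q|+\theta\cdot(z-z_Q)+O(M^{-2b}). \]
So on the set where $|\zeta_{x,r}|\le M^{\eta a/2}$, the number $\theta\cdot z$ lies in an interval of length $O(M^{\eta a/2}R^{-1}+M^{-2b})$. This is at most $M^{-b-K}$ for large $a$. We have now restricted $j+1$ orthogonal coordinates of $z$ to intervals of length at most $2M^{-b-K}$. Hence all but $2M^{-Kd}$ of the measure lies in $O_d(M^{Km})$ cubes of $\cD_{b+K}$. Applying Cauchy--Schwarz separately to these cubes and to the remaining ones proves \eqref{narrow}.

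Fix $K$ so that $C_2^{1/K}\le M^{\de/8}$, and then fix $\eta\in(0,\frac1{10})$ so that $9\eta Kd\le\de/4$.

\medskip
\textbf{Step 2.} Put $n=\lfloor a/K\rfloor$ and fix $r$. In this step all cells have the phase $\zeta_{x,r}$, which we omit from the notation. For $Q\in\cD_{nK}$, let $Q^0,\dots,Q^{n-1}$ be its ancestors of levels $0,K,\dots,(n-1)K$. Thus $Q^0=[0,1)^d$. Summing over one generation at a time, we get
\[ \sum_{Q\in\cD_{nK}}f(Q)^{1/2}\prod_{i=0}^{n-1}\Theta(Q^i)^{-1}=f(Q^0)^{1/2}. \]
Call $Q$ \textbf{poor} if \eqref{narrow} fails for at most $9\eta a$ of these ancestors. For a poor cube,
\[ \prod_{i=0}^{n-1}\Theta(Q^i)\le(C_2M^{Km/2})^nM^{9\eta aKd/2}\le M^{ma/2+\de a/4}. \]
Also $f(Q)\le\nu(Q)\lesssim M^{-sa}$. Therefore
\[ \sum_{Q\text{ poor}}f(Q)\lesssim M^{(m-s)a/2+\de a/4}f(Q^0)^{1/2}. \]

We now integrate in $r$. The values of $R|x-z|$ on $[0,1)^d$ lie in an interval of length $O(R)$. Using Cauchy--Schwarz on this interval, and the decay of $w$ outside it, we obtain
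\[ \int f(Q^0,\zeta_{x,r})^{1/2}dr\lesssim(RA)^{1/2}+A\lesssim AM^{a/2}. \]
By \eqref{tag}, the probability that $Q_{nK}(y)$ is poor for the phase $\zeta_{x,y,t}$ is
\[ \lesssim M^{(1+m-s)a/2+\de a/4}=M^{-\de a/4}. \]

\textbf{Step 3.} Write $\zeta=\zeta_{x,y,t}$. For each $b$, \eqref{tag} gives
\[ \bE_{y,t}\,\nu_{Q_b(y),\zeta}\{|\zeta|>M^{\eta a/2}\}=\bP(|t|>M^{\eta a/2})\lesssim A^3M^{-3\eta a/2}. \]
By Markov's inequality, all the cells $(Q_b(y),\zeta)$ with $0\le b\le a$ are thin outside an event of probability $O(M^{-\eta a})$. Suppose that they are all thin and that fewer than $6\eta a$ of them are wide. By Step 1, \eqref{narrow} fails for at most $8\eta a+2\le9\eta a$ levels, so $Q_{nK}(y)$ is poor. Step 2 now completes the proof.
\end{proof}

\section{An estimate for the good part}\label{secgood}

Take $\lambda$ and $\eta$ from Lemma \ref{widelem}, and fix $\kappa>0$ so small that
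\begin{equation}\label{kappa}
3\kappa+6\kappa\log_M(1/p_0)\le\frac14.
\end{equation}
We keep the parameters \eqref{parameters}, and put
\[ b_0=\lceil\eta a\rceil,\qquad b_1=\lfloor(1-\eta)a\rfloor,\qquad\mathcal K_{a,R}(t)=\frac RA\,\psi(Rt). \]

\begin{proposition}\label{goodprop}
For large $a$, uniformly in $M^{a-2}\le R\le M^{a+2}$,
\[ \bE_\om\sum_{Q\in\mathcal G_a(\om)}\big\|\mathcal K_{a,R}*d^{x(\om)}_*(\nu|_Q)\big\|_{L^1(\R)}\lesssim e^{-\sqrt a}. \]
\end{proposition}

We need two lemmas, in which $(y,t)$ is fixed and only the path is random. In these lemmas we abbreviate $\zeta_x=\zeta_{x,y,t}$. To a level $b\in[b_0,b_1]$ we associate the depth
\[ u=u(b):=a+3-b\in[\eta a,a]. \]
A pin \emph{below} a vertex is the pin of a path through that vertex. We say that $b$ is \textbf{active} for $\om$ if
\begin{enumerate}
\item $\dist(y,\Pi_{\om|u})\ge a^{-\kappa}$, and
\item there is a pin $x$ below $\om|u$ such that $(Q_b(y),\zeta_x)$ is wide for $x$.
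\end{enumerate}
Whether $b$ is active depends only on the vertex $\om|u$.

\begin{lemma}\label{activelem}
If $a$ is large and $b$ is active, then $\om|u$ has a descendant of depth $u+L+1$ such that $(Q_b(y),\zeta_{x'})$ is contracting for every pin $x'$ below this descendant.
\end{lemma}
\begin{proof}
Write $Q=Q_b(y)$ and $v_i=v_i(\om|u)$. Let $x$ be the pin in condition (2), and put $\ell=|z_Q-x|\sim1$ and $\theta=(z_Q-x)/\ell$.

Let $x',x''$ be any two pins below $\om|u$, and put $\si=\zeta_{x''}-\zeta_{x'}$. Then $\si(y)=0$, and for $z\in Q$,
\begin{equation}\label{gradient}
\begin{split}
\nabla\si(z)&=R\Big(\frac{z-x''}{|z-x''|}-\frac{z-x'}{|z-x'|}\Big)\\
&=-\frac R\ell\,\pi_{\theta^\perp}(x''-x')+O\big(RM^{-u}(M^{-u}+M^{-b})\big).
\end{split}
\end{equation}
Since all pins are at distance at least $7$ from $Q$, the first line gives
\[ |\nabla\si|\le R|x''-x'|\le6RM^{-u}\le6M^{b-1}. \]
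Hence $\|\si\|_Q\le6\sqrt d/M\le1$. In particular, by \eqref{slow}, the measures $\nu_{Q,\zeta_{x'}}$ and $\nu_{Q,\zeta_x}$ are comparable for every pin $x'$ below $\om|u$.

The pin $x$ is within $3M^{-u}$ of $\Pi_{\om|u}$, and $z_Q$ is within $\sqrt dM^{-b}$ of $y$. Both distances are exponentially small in $a$. So condition (1) shows that $\theta$ makes an angle $\gtrsim a^{-\kappa}$ with $\operatorname{span}\{v_1,\dots,v_j\}$. By Definition \ref{deftree}(ii), the vectors $\pi_{\theta^\perp}v_i$ span a $j$-dimensional subspace $W\perp\theta$, and
\[ \sum_{i=1}^j\langle\pi_{\theta^\perp}v_i,z\rangle^2\gtrsim a^{-2\kappa}|\pi_Wz|^2\qquad(z\in\R^d). \]
By wideness, we can fix $1\le i\le j$ such that
\begin{equation}\label{variance}
\Var_{\nu_{Q,\zeta_x}}\big(\langle\pi_{\theta^\perp}v_i,z\rangle\big)\gtrsim a^{-2\kappa}M^{-2b}.
\end{equation}

Consider two descendants of $\om|u$. The first is reached by passing to child $0$, the second by passing to child $i$, and in both cases we then pass to child $0$ another $L$ times. Let $x'$ be any pin below the first, and $x''$ any pin below the second. Then $x''-x'=M^{-u}(v_i+O(M^{-L}))$. Since $RM^{-u}\sim M^b$, \eqref{gradient} gives
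\[ \si(z)=-\ell^{-1}RM^{-u}\langle\pi_{\theta^\perp}v_i,z-y\rangle+O(a^{-6\kappa})\qquad(z\in Q). \]
By \eqref{variance}, the variance of $\si$ under $\nu_{Q,\zeta_{x'}}$ is $\gtrsim a^{-2\kappa}$. For large $a$ this exceeds $C_1\ga=C_1a^{-3\kappa}$. By Lemma \ref{dichotomy}, one of $(Q,\zeta_{x'})$ and $(Q,\zeta_{x''})$ is contracting.

This holds for every pair $(x',x'')$ as above. So either all the pins $x'$ give contracting cells, or all the pins $x''$ do.
\end{proof}

Let $N=N(y,\zeta_{x(\om),y,t})$ be the number of contracting levels in $[b_0,b_1]$, as in Lemma \ref{iterate}.

\begin{lemma}\label{countlem}
Let $\mathcal A$ be the event that at least $\eta a$ levels are active. Uniformly in $(y,t)$,
\[ \bE_\om\big[1_{\mathcal A}(1-\ga)^{N/L}\big]\lesssim e^{-2\sqrt a}. \]
\end{lemma}
\begin{proof}
Let $I_b$ be the indicator of the event that $b$ is active. For each vertex at which this happens, fix a descendant as in Lemma \ref{activelem}. Let $J_b$ be the indicator of the event that $b$ is active and the path passes through the chosen descendant. Then $N\ge\sum_bJ_b$. Moreover, $J_b$ is determined by $\om|(u(b)+L+1)$, and
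\[ \bE\big[J_b\ \big|\ \om|u(b)\big]\ge pI_b,\qquad p:=p_0^{L+1}. \]

Put $q=1-(1-\ga)^{1/L}\ge\ga/L$. Let $\mathcal C$ be the set of levels in one residue class modulo $L+1$. Successive conditioning along the path gives
\[ \bE_\om\prod_{b\in\mathcal C}\frac{1-qJ_b}{1-qpI_b}\le1. \]
On $\mathcal A$, one of the $L+1$ classes contains at least $\eta a/(L+1)$ active levels. Hence
\[ \bE_\om\big[1_{\mathcal A}(1-q)^N\big]\le(L+1)\exp\Big(-\frac{qp\eta a}{L+1}\Big). \]
Since $M^L\le Ma^{6\kappa}$, we have $L\lesssim\log a$, and \eqref{kappa} gives $\ga p\gtrsim a^{-1/4}$. So the quantity $qp\eta a/(L+1)$ is $\gtrsim a^{3/4}(\log a)^{-2}$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{goodprop}]
Fix a pin $x$ and a cube $Q\in\cD_{b_0}$, and put
\[ g(r)=\int_Q\psi(r-R|x-z|)\,d\nu(z). \]
Then $\|\mathcal K_{a,R}*d^x_*(\nu|_Q)\|_1=A^{-1}\|g\|_1$, and
\[ g(r+\cdot)=f(Q,\zeta_{x,r})\,h(Q,\zeta_{x,r}). \]
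Since $w\sim1$ on $[0,A]$, Cauchy--Schwarz gives
\[ A^{-1}\int_0^A|g(r+t)|\,dt\lesssim f(Q,\zeta_{x,r})S(Q,\zeta_{x,r}). \]
Integrating in $r$ and using \eqref{tag}, we obtain
\[ \|\mathcal K_{a,R}*d^x_*(\nu|_Q)\|_1\lesssim\bE_{y,t}\big[1_Q(y)S(Q,\zeta_{x,y,t})\big]. \]
By Lemma \ref{iterate} and \eqref{tag},
\[ \bE_{y,t}\big[1_Q(y)S(Q,\zeta_{x,y,t})^2\big]\lesssim\bE_{y,t}\big[1_Q(y)(1-\ga)^{N(y,\zeta_{x,y,t})/L}\big]. \]
Now sum over $Q\in\mathcal G_a(\om)$, average over $\om$, and apply Cauchy--Schwarz. It remains to prove that
\begin{equation}\label{remains}
\bE_{\om,y,t}\big[1_{\{Q_{b_0}(y)\in\mathcal G_a(\om)\}}(1-\ga)^{N/L}\big]\lesssim e^{-2\sqrt a}.
\end{equation}

Apply Lemma \ref{widelem} with $x=x(\om)$. Its exceptional event contributes $O(M^{-ca})$ to \eqref{remains}. Outside this event, at least $3\eta a$ levels in $[b_0,b_1]$ satisfy condition (2) in the definition of an active level. If $Q_{b_0}(y)\in\mathcal G_a(\om)$, then $y$ is within $\sqrt dM^{-b_0}\le a^{-\kappa}$ of an $a$-good point. In that case condition (1) fails for at most $\eta a$ levels, and so $\mathcal A$ holds. Thus \eqref{remains} follows from Lemma \ref{countlem} and Fubini's theorem.
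\end{proof}

\section{Proof of Proposition \ref{reduced}}\label{secproof}

Let $\vartheta$ be a smooth, real, even function which equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Let $\Phi_a$ be the Fourier multiplier with symbol $\vartheta(M^{-a}\xi)$. The symbol of $\Phi_a-\Phi_{a-1}$ is supported in $M^{a-1}\le|\xi|\le2M^a$. We have $\wh{\mathcal K}_{a,R}(\xi)=\wh\phi(A(\xi/R-1))$. So for positive $\xi$ in this range,
\[ \int_{M^{a-2}}^{M^{a+2}}\wh{\mathcal K}_{a,R}(\xi)\frac{dR}R=\int_0^\infty\wh\phi(A(v-1))\frac{dv}v. \]
The right-hand side is independent of $\xi$ and comparable to $A^{-1}$. The positive-frequency part of $\Phi_a-\Phi_{a-1}$ has a kernel of $L^1$ norm $O(1)$. On a real measure, the negative-frequency part is the complex conjugate of the positive-frequency part. Hence every finite real measure $\varrho$ on $\R$ satisfies
\[ \|(\Phi_a-\Phi_{a-1})\varrho\|_1\lesssim A\int_{M^{a-2}}^{M^{a+2}}\|\mathcal K_{a,R}*\varrho\|_1\frac{dR}R. \]
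Since $\sum_aa^{6\kappa}e^{-\sqrt a}<\infty$, Proposition \ref{goodprop} shows that for almost every $\om$,
\begin{equation}\label{summable}
\sum_a\sum_{Q\in\mathcal G_a(\om)}\big\|(\Phi_a-\Phi_{a-1})d^{x(\om)}_*(\nu|_Q)\big\|_1<\infty.
\end{equation}

Fix a path $\om$ for which both \eqref{summable} and the conclusion of Lemma \ref{goodlem} hold, and put $x=x(\om)$. For $a_0\ge1$, let $G(a_0)$ be the set of points that are $a$-good for all $a\ge a_0$. For $a\ge a_0$, let $Z_a$ be the union of the cubes of $\cD_{\lceil\eta a\rceil}$ that meet $G(a_0)$. All these cubes belong to $\mathcal G_a(\om)$, and the sets $Z_a$ decrease. Put $\varrho_a=d^x_*(\nu|_{Z_a})$. For $a>a_0$,
\[ \Phi_a\varrho_a-\Phi_{a-1}\varrho_{a-1}=(\Phi_a-\Phi_{a-1})\varrho_a+\Phi_{a-1}(\varrho_a-\varrho_{a-1}). \]
The first terms on the right are summable in $L^1$ by \eqref{summable}. The second terms have $L^1$ norm $\lesssim\nu(Z_{a-1}\setminus Z_a)$, so they are summable as well. Hence $\Phi_a\varrho_a$ converges in $L^1$.

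On the other hand, $\varrho_a$ converges in total variation to $\varrho_\infty=d^x_*(\nu|_{\bigcap_aZ_a})$. So $\Phi_a\varrho_a\to\varrho_\infty$ in the sense of distributions, and $\varrho_\infty$ is absolutely continuous. The same is then true of $d^x_*(\nu|_{G(a_0)})\le\varrho_\infty$. By Lemma \ref{goodlem}, the sets $G(a_0)$ increase to a set of full $\nu$-measure. Therefore $d^x_*\nu$ is absolutely continuous. This proves Proposition \ref{reduced}, and with it Theorem \ref{main}. \qed

\section{Sets with equal Hausdorff and packing dimension}\label{secexample}

We close with a digit version of Falconer's example \cite{Falconer}. It shows that the gain in odd dimensions in Corollary \ref{corAD} does not extend to the class of sets considered in \cite{Shmerkin,SW,Liu}.

\begin{proposition}
For every $0<s<\frac d2$, there is a compact set $E\subset\R^d$ with $\dimH(E)=\dimP(E)=s$ and $|\De(E)|=0$.
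\end{proposition}
\begin{proof}
Put $\al=s/d<\frac12$, $a_n=n!$ and $m_n=(n-3)!$. Define
\[ I=\bigcup_{n\ge5}\big\{i\in\Z:\ a_{n-1}<i\le a_n-2a_{n-1},\ \ (i\bmod m_n)\in[0,\al m_n]\big\}. \]
Since $m_n=o(a_{n-1})$ and $a_{n-1}=o(a_n)$, the set $I$ has natural density $\al$. Let $E$ be the $d$-fold product of $\{\sum_{i\in I}\e_i2^{-i}:\e_i\in\{0,1\}\}$. The natural measure on $E$ gives mass $r^{s+o(1)}$, uniformly, to the balls of radius $r$ centered on $E$. So both dimensions of $E$ equal $s$.

We claim that $I+I$ misses the interval $(a_n-(1-2\al)m_n,a_n)$. A sum of two elements of the $n$th block has residue in $[0,2\al m_n]$ modulo $m_n$, and $m_n$ divides $a_n$. A sum involving a later block exceeds $a_n$. Every other sum is at most $a_n-a_{n-1}$. This proves the claim.

Every squared distance in $E$ has the form $\sum_{l\in I+I}c_l2^{-l}$, with integers $|c_l|\le dl$. By the claim, it lies within $O(a_n2^{-a_n})$ of $2^{-l_n}\Z$, where $l_n=\lfloor a_n-(1-2\al)m_n\rfloor$. Hence the set of squared distances has measure $\lesssim a_n2^{-(1-2\al)m_n}$, which tends to $0$.
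\end{proof}

\end{document}
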